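\documentclass[a4paper, 11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{ex}[defin]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\supp}{\operatorname{supp}}

\title[A Liouville theorem under an upper curvature bound]{A Liouville theorem for geodesically complete spaces with curvature bounded above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\footnotesize
\begin{abstract}
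We prove Liouville's theorem for complete, locally compact, geodesically complete spaces with curvature bounded above. The Liouville measure on the unit vectors of the top-dimensional part lifts to a canonical measure on the space of geodesics, and this lift is invariant under the geodesic flow. No smooth or polyhedral structure is assumed. The lift is explicit, because along almost every geodesic the number of branches at a point equals the rank of the top local homology group. For homology manifolds we obtain a measure-preserving flow, defined almost everywhere. For unimodular groups of finite covolume acting on CAT$(0)$-spaces we deduce Poincar\'e recurrence and, when the branching of geodesics is totally disconnected, the duality condition.
\end{abstract}
\normalsize

\tableofcontents

\section{Introduction}
Continuing his work with Sambusetti \cite{CS23,CS24}, Cavallucci showed in \cite{Cav23} that the quotients $G\backslash X$ form a Gromov-Hausdorff compact class. Here $X$ is a proper, geodesically complete, $(P_0,r_0)$-packed CAT$(0)$-space, and $G$ is a closed, totally disconnected, unimodular group of isometries of codiameter at most $D_0$. These quotients are the singular counterparts of closed nonpositively curved manifolds. Much of the global theory of such manifolds, rank rigidity included, starts from the invariance of the Liouville measure under the geodesic flow (cp. \cite{Bal95}). The purpose of this paper is to prove this invariance for the singular spaces, and in fact under any upper curvature bound.

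We need some notation. By a \emph{GCBA-space} we mean a complete, locally compact length space $X$ with curvature bounded above, of finite dimension $n\geq 1$, in which every local geodesic can be extended. A \emph{geodesic} is a local geodesic with unit speed. The space $\G X$ of geodesics $\gamma\colon\R\to X$ carries the \emph{geodesic flow} $\Phi_t\gamma=\gamma(\cdot+t)$ and the \emph{flip} $\gamma\mapsto\gamma(-\,\cdot)$. Let $\mu$ be the $n$-dimensional Hausdorff measure of $X$. By the work of Lytchak and Nagano \cite{LN19}, the set $\Reg$ of points whose tangent cone is isometric to $\R^n$ has full $\mu$-measure. So the bundle $S\Reg$ of unit vectors based at points of $\Reg$ has a \emph{Liouville measure}
$$d\lambda=d\mu(x)\,dv,$$
where $dv$ is the volume of the round unit sphere of the tangent cone.

Geodesics branch, so a unit vector does not determine a geodesic. The problem is therefore to lift $\lambda$ to a flow-invariant measure on $\G X$. For polyhedra this was done by Ballmann and Brin, as a step in their work on rank rigidity.

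\begin{theorem}[\textup{\cite[\S 3]{BB95}}]
\label{theo-intro-BB}
Let $X$ be a locally finite, purely $n$-dimensional simplicial complex without boundary, with a complete, piecewise smooth Riemannian metric. Start a geodesic from a $\lambda$-distributed vector and, each time it meets an $(n-1)$-face, let it enter one of the other adjacent $n$-simplices with equal probability. The resulting measure on geodesics is invariant under the geodesic flow.
\end{theorem}

The proof uses the classical Liouville theorem inside each simplex. A general GCBA-space has no such pieces: its singular points can be dense, and its metric tensor is only of bounded variation. Under a \emph{lower} curvature bound the analogous problem was reduced by Kapovitch, Lytchak and Petrunin \cite{KLP21} to the vanishing of the metric-measure boundary, which was then proved by Bru\`e, Mondino and Semola \cite{BMS23}. That route is closed here, since the metric-measure boundary of a branching graph does not vanish. As far as we know, the problem was open under an upper curvature bound. Our main result solves it.

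\begin{theorem}[Liouville Theorem]
\label{theo-intro-Liouville}${}$\\
Let $X$ be a \textup{GCBA}-space. There is a unique Radon measure $\m$ on $\G X$ with the following properties.
\begin{itemize}
\item[(i)] $\m$ is invariant under the geodesic flow.
\item[(ii)] $\m$-almost every $\gamma$ satisfies $\gamma(0)\in\Reg$, and the map $\gamma\mapsto\gamma'(0)$ sends $\m$ to $\lambda$.
\item[(iii)] For $\lambda$-almost every $v$, the geodesics $[0,+\infty)\to X$ with initial vector $v$ form a locally finite tree. Conditionally on $\gamma'(0)=v$, the ray $\gamma|_{[0,+\infty)}$ is the random path in this tree that chooses among the branches with equal probability at every branch point.
\end{itemize}
Moreover $\m$ is invariant under the flip and under the isometries of $X$.
\end{theorem}

For homology manifolds, whose quotients are the subject of the compactness theorem of \cite{CS24}, no random choice is needed.

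\begin{corollary}
\label{cor-intro-manifolds}
Let $X$ be a \textup{GCBA}-space which is a homology manifold. Then $\lambda$-almost every $v\in S\Reg$ is the initial vector of exactly one $\gamma_v\in\G X$. For every $t\in\R$ the map $v\mapsto\gamma_v'(t)$ is defined almost everywhere and preserves $\lambda$.
\end{corollary}

We now go back to group actions on a CAT$(0)$-space $X$. Two points $\xi,\eta\in\partial X$ are \emph{$G$-dual} if there are $g_k\in G$ with $g_kx\to\xi$ and $g_k^{-1}x\to\eta$ for $x\in X$. The group $G$ satisfies the \emph{duality condition} of Chen and Eberlein \cite{CE80} if the endpoints of every geodesic line are $G$-dual. Unimodularity, which is the defining assumption in \cite{Cav23}, is what allows $\m$ to descend to the quotient. The covolume of $G$ is defined in Section \ref{subsec-recurrence}; it is finite when $G$ is cocompact.

\begin{theorem}[Recurrence]
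\label{theo-intro-recurrence}
Let $X$ be a proper, geodesically complete, finite-dimensional \textup{CAT}$(0)$-space, and let $G<\textup{Isom}(X)$ be closed, unimodular and of finite covolume. Then:
\begin{itemize}
\item[(i)] $\m$-almost every geodesic is recurrent modulo $G$, and the endpoints of every geodesic in $\supp\m$ are $G$-dual;
\item[(ii)] for every $x\in\overline\Reg$ and every $p\neq x$ there is $\gamma\in\supp\m$ such that $\gamma(0)=x$ and $\gamma|_{[0,+\infty)}$ extends the segment $[p,x]$. In particular every vector of $S\Reg$ is tangent to a line with $G$-dual endpoints;
\item[(iii)] every continuous, convex, $G$-invariant function on $X$ attains its minimum at all points of $\overline\Reg$. In particular it is constant if $\Reg$ is dense.
\end{itemize}
\end{theorem}

Item (iii) extends a theorem of Bishop and O'Neill \cite{BO69}. We say that $X$ has \emph{totally disconnected branching} if the set
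$$E(x,z,\rho)=\lbrace y\in X \text{ s.t. } z\in[x,y],\ d(z,y)=\rho\rbrace$$
is totally disconnected for all $x\neq z$ and $\rho>0$. This holds if geodesics do not branch, however irregular the metric is. It also holds for locally finite Euclidean buildings, and it passes to products.

\begin{corollary}[Duality]
\label{cor-intro-duality}
Let $X$ and $G$ be as in Theorem \ref{theo-intro-recurrence}. If $X$ has totally disconnected branching, then $\supp\m=\G X$ and $G$ satisfies the duality condition.
\end{corollary}

Ballmann asked whether the duality condition holds for every geometric action on a geodesically complete CAT$(0)$-space (cp. \cite[\S III.1]{Bal95}). We do not settle this question in full: the measure $\m$ need not have full support, as Example \ref{ex-cone} shows. In Section \ref{subsec-entropy} we give one more application, a bound on the mean rate of branching that is uniform on the class of \cite{Cav23}.
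\vspace{1mm}

The proof of Theorem \ref{theo-intro-Liouville} has to overcome two difficulties. The first is the lack of a geodesic equation. We replace it with the symmetry of the Jacobian of the logarithm, $J(x,y)=J(y,x)$. The link between this symmetry and Liouville's theorem is classical, and it is also used in \cite{KLP21}. In Section \ref{sec-Jacobian} we show that the symmetry survives in our setting: both Jacobians are computed from the mixed second derivatives of $d^2$, and derivatives of distributions commute. It follows that the measure which \emph{counts} the geodesics issuing from a $\lambda$-distributed vector is invariant under the flip.

The second difficulty is to turn this counting measure into a probability over each vector without destroying its symmetry. This would be impossible if, say, two families of geodesics merged into one without splitting again. We need the number of branches at a point to be the same in the two directions of time, and we have no description of the singular set to rely on. The solution is a result of independent interest, which identifies this number with a topological invariant of the point. Set
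$$b(z):=\dim H_n(X,X\setminus\lbrace z\rbrace;\mathbb{Z}/2).$$

\begin{theorem}
\label{theo-intro-branching}
Let $X$ be a \textup{GCBA}-space. For $\lambda$-almost every $v\in S\Reg$ the following holds. For every $T>0$ there are only finitely many geodesics $\gamma\colon[0,T]\to X$ with initial vector $v$, and each of them has exactly $b(\gamma(T))$ germs of extensions beyond $T$.
\end{theorem}

At an interior point of an $(n-1)$-face shared by $q$ simplices one has $b=q-1$, so we recover the weights of Theorem \ref{theo-intro-BB}. The proof of Theorem \ref{theo-intro-branching} starts from the fact that the complement of a shadow is contractible, an idea used for homology manifolds by P.~Thurston \cite{Thu96}.

\section{Preliminaries}
\label{sec-preliminaries}

Until the end of Section \ref{sec-Liouville}, $X$ is a GCBA-space of dimension $n$. It is proper by the Hopf-Rinow theorem. After rescaling we can assume that its curvature is at most $1$. Our general references are \cite{BH99} and \cite{LN19}.

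\subsection{Small balls}
\label{subsec-small}
For every compact set $K\subseteq X$ we fix $r=r(K)\in(0,\frac{1}{100})$ such that $\overline B(x,10r)$ is a convex CAT$(1)$ subspace for all $x\in K$. We call these balls \emph{small}. Two points of a small ball are joined by a unique geodesic inside it. This geodesic is minimizing and depends continuously on its endpoints. The distance from a point of a small ball is a convex function on that ball, so the balls contained in it are convex too.

We denote by $\Sigma_x$ the space of directions at $x$ and by $T_x$ the tangent cone. Every direction is the initial direction of a geodesic. If $x,y$ lie in a small ball, then $\log_xy\in T_x$ is the vector of length $d(x,y)$ pointing to $y$. The map $\log_x$ is $2$-Lipschitz on the small ball. Two geodesics issuing from $x$ join to form a geodesic if and only if their angle at $x$ is $\pi$.

\begin{lemma}
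\label{lemma-first-variation}
Let $x\neq y$ be interior points of a small ball, and let $\xi\in\Sigma_x$ be the direction of $y$. Then, as $x'\to x$,
$$d(x',y)=d(x,y)-\langle\xi,\log_xx'\rangle+o(d(x,x')).$$
\end{lemma}
\begin{proof}
Fix a small $\rho>0$. For $z$ in the compact sphere of radius $\rho$ around $x$, let $\sigma_z$ be the geodesic $[x,z]$. Every $x'$ close to $x$ is of the form $\sigma_z(t)$. The continuous functions $z\mapsto\frac1t\big(d(\sigma_z(t),y)-d(x,y)\big)$ decrease as $t\downarrow0$, by convexity. By the first variation formula their limit is $-\cos\angle_x(y,z)$, which is continuous in $z$. By Dini's theorem the convergence is uniform.
\end{proof}

\subsection{Regular points and the Liouville measure}
\label{subsec-regular}
The only part of the structure theory that we use is the following.

\begin{prop}[\textup{\cite[Theorems 1.1--1.4 and \S 11]{LN19}}]
\label{prop-LN}
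The measure $\mu$ is locally finite. The set $\Reg$ is Borel and non-empty, and $\mu(X\setminus\Reg)=0$. Every neighbourhood of a point $x\in\Reg$ contains an open set $U\ni x$ and points $p_1,\ldots,p_n\notin U$ such that
$$F=(d(p_1,\cdot),\ldots,d(p_n,\cdot))$$
is a bi-Lipschitz homeomorphism from $U$ onto an open subset of $\R^n$.
\end{prop}

We call $\psi=F^{-1}$ a \emph{chart}. Let $x\in U\cap\Reg$ and $p=F(x)$. By Lemma \ref{lemma-first-variation} there is a linear map $D_x\colon T_x\to\R^n$ such that $F(x')=p+D_x\log_xx'+o(d(x,x'))$. It is invertible because $F$ is bi-Lipschitz. Setting $A_p=D_x^{-1}$ we get
\begin{equation}
\label{eq-chart}
\log_x\psi(p+h)=A_ph+o(|h|).
\end{equation}
The maps $A_p$ are uniformly bounded. By \eqref{eq-chart} the metric differential of $\psi$ at $p$ is $h\mapsto|A_ph|$. So the area formula of Kirchheim \cite{Kir94} gives
\begin{equation}
\label{eq-density}
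\mu(\psi(E))=\int_E|\det A_p|\,dp
\end{equation}
for every Borel set $E\subseteq F(U)$.

We give $S\Reg=\bigsqcup_{x\in\Reg}\Sigma_x$ the Borel structure defined by the maps $(x,v)\mapsto(x,D_xv)$. The norm $|A_ph|$ is a Borel function of $(p,h)$, being a limit of difference quotients. Hence $\lambda$ is a Borel measure on $S\Reg$. It is invariant under $v\mapsto-v$.

\subsection{Spaces of geodesics}
For $T>0$ let $\G_T$ be the space of geodesics $[0,T]\to X$, with the uniform topology. Its flip is $\gamma\mapsto\gamma(T-\cdot)$. We give $\G X$ the compact-open topology. On all these spaces the map $\gamma\mapsto\gamma(0)$ is proper.

If $\gamma(t)\in\Reg$, then $\gamma$ has a well-defined velocity $\gamma'(t)\in S\Reg$. It is a Borel function of $\gamma$, because in a chart it is a limit of difference quotients. The flip changes its sign. Whenever we write $\gamma'(t)=v$, it is understood that $\gamma(t)\in\Reg$. For $v\in S\Reg$ we set
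$$\G_T(v):=\lbrace\gamma\in\G_T \text{ s.t. } \gamma'(0)=v\rbrace.$$

We will often sum a non-negative Borel function over the fibres of a Borel map. Such sums are universally measurable, since the set of fibres that contain at least $j$ points of a given Borel set is analytic. All our measures are tacitly completed.

\section{The Jacobian of the logarithm}
\label{sec-Jacobian}

Let $x,y\in\Reg$ be interior points of a small ball. We say that $\log_x$ is \emph{differentiable} at $y$ if there is a linear map $L\colon T_y\to T_x$ such that
$$\log_xy'=\log_xy+L(\log_yy')+o(d(y,y')).$$
In this case we set $J(x,y):=|\det L|$. In all other cases we set $J(x,y):=0$. The function $J$ is Borel and bounded by $2^n$. We say that $y$ is \emph{non-degenerate for $x$} if $J(x,y)>0$; in particular $y\in\Reg$.

Let $\psi'$ be a chart with $\psi'(q)=y$, and let $A'_q$ be the corresponding linear map. By \eqref{eq-chart}, $\log_x$ is differentiable at $y$ if and only if $\log_x\circ\,\psi'$ is differentiable at $q$, and then
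\begin{equation}
\label{eq-J-chart}
|\det D_q(\log_x\circ\,\psi')|=J(x,y)\,|\det A'_q|.
\end{equation}

In the rest of this section $K$ is compact and $r=r(K)$.

\begin{prop}
\label{prop-symmetry}
For $\mu\otimes\mu$-almost every $(x,y)\in K\times K$ with $d(x,y)<r$ we have $J(x,y)=J(y,x)$.
\end{prop}
\begin{proof}
It is enough to prove the equality almost everywhere on $U\times U'$, where $U$ and $U'$ are the images of two charts $\psi$ and $\psi'$ inside one small ball. Consider the Lipschitz function
$$\Theta(p,q)=\tfrac12\,d(\psi(p),\psi'(q))^2.$$
For almost every $p$ the point $x=\psi(p)$ belongs to $\Reg$. For such $p$ and for \emph{every} $q$, Lemma \ref{lemma-first-variation} and \eqref{eq-chart} give
$$\nabla_p\Theta(p,q)=-A_p^{*}\,\log_x\psi'(q).$$
The right-hand side is Lipschitz in $q$, with a constant independent of $p$. We integrate by parts in $q$ for fixed $p$ and apply Fubini's theorem. This shows that the matrix of distributions $(\partial_{q_j}\partial_{p_i}\Theta)_{ij}$ is the bounded function $-A_p^{*}\,D_q(\log_x\circ\,\psi')$. By \eqref{eq-J-chart}, with $y=\psi'(q)$,
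$$|\det(\partial_{q_j}\partial_{p_i}\Theta)|=|\det A_p|\,|\det A'_q|\,J(x,y)\quad\text{almost everywhere}.$$
Exchanging the roles of the two variables we get
$$|\det(\partial_{p_i}\partial_{q_j}\Theta)|=|\det A_p|\,|\det A'_q|\,J(y,x)\quad\text{almost everywhere}.$$
The left-hand sides agree, because derivatives of distributions commute.
\end{proof}

\begin{prop}
\label{prop-area}
Let $x\in K\cap\Reg$ and let $h\geq0$ be a Borel function on $B(x,3r)$. Then
\begin{equation}
\label{eq-area}
\int_{B(x,3r)}h(y)\,J(x,y)\,d\mu(y)=\int_0^{3r}t^{n-1}\int_{\Sigma_x}\ \sum_{\gamma\in\G_t(v)}h(\gamma(t))\,dv\,dt.
\end{equation}
\end{prop}
\begin{proof}
The set $B(x,3r)\setminus\Reg$ is $\mu$-null, so its image under the Lipschitz map $\log_x$ is a null subset of $T_x$. We split $B(x,3r)\cap\Reg$ into countably many Borel sets, each contained in the image of a chart, and apply the Euclidean area formula on each of them. By \eqref{eq-density} and \eqref{eq-J-chart}, the left-hand side of \eqref{eq-area} equals
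$$\int_{T_x}\ \sum_{y\in\log_x^{-1}(u)}h(y)\,du.$$
It remains to write $u=tv$ in polar coordinates, and to observe that $\gamma\mapsto\gamma(t)$ is a bijection from $\G_t(v)$ to $\log_x^{-1}(tv)$.
\end{proof}

\begin{lemma}
\label{lemma-generic}
For $\lambda$-almost every $v$ based at a point $x\in K$ the following hold:
\begin{itemize}
\item[(a)] the set $\log_x^{-1}(tv)$ is finite for every $t\in(0,3r)$;
\item[(b)] for almost every $t\in(0,3r)$, all the points of $\log_x^{-1}(tv)$ are non-degenerate for $x$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq-area} with $h=1$, the set $\G_t(v)$ is finite for almost every $(t,v)$. Its cardinality is non-decreasing in $t$, since geodesics can be extended. This gives (a). For (b) let $h$ be the characteristic function of $\lbrace J(x,\cdot)=0\rbrace$, so that the left-hand side of \eqref{eq-area} vanishes.
\end{proof}

\section{Branching and local homology}
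\label{sec-branching}

In this section we prove a local version of Theorem \ref{theo-intro-branching}. Homology is singular homology with coefficients in $\mathbb{F}=\mathbb{Z}/2$. For $A\subseteq V$ we write $H_n(V|A):=H_n(V,V\setminus A)$.

\begin{defin}
\label{def-good}
A vector $v\in S\Reg$ is \emph{$T$-good} if $\G_T(v)$ is finite and the following holds for every $\gamma\in\G_T(v)$ and every $t\in[0,T)$: the elements of $\G_T(v)$ that agree with $\gamma$ on $[0,t]$ have exactly $b(\gamma(t))$ distinct germs to the right of $t$. The vector $v$ is \emph{good} if it is $T$-good for every $T$.
\end{defin}

A $T$-good vector is $S$-good for all $S<T$. Notice also that $b=1$ on $\Reg$, by Proposition \ref{prop-LN}.

\begin{prop}
\label{prop-branching}
Let $K$ be compact and $r=r(K)$. Every $v$ based at a point $x\in K\cap\Reg$ and satisfying \textup{(a)} and \textup{(b)} of Lemma \ref{lemma-generic} is $r$-good.
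\end{prop}
\begin{proof}
Let $\mathcal T$ be the set of points $y\in B(x,3r)$ such that $\log_xy\in[0,+\infty)\cdot v$. We call $d(x,y)$ the \emph{level} of $y$. By (a), the part of $\mathcal T$ below any level $t<3r$ is a finite union of segments issuing from $x$, hence a finite tree rooted at $x$.

Fix $z\in\mathcal T$ of level $s<r$; the case $z=x$ is allowed. Let $k$ be the number of edges of $\mathcal T$ that leave $z$ towards higher levels. We have to show that $k=b(z)$. Choose $s_1\in(s,3r)$ such that $\mathcal T$ has no branch point of level in $(s,s_1]$. We call $t\in(s,s_1)$ \emph{regular} if all the points of $\log_x^{-1}(tv)$ are non-degenerate for $x$. By (b), regular levels accumulate at $s$.
\vspace{1mm}

\noindent\textbf{The shadow of $z$.} Let $x_0$ be a point at distance $r$ from $x$ in the direction $-v$, and let $V=B(x_0,4r)$. This is a convex open subset of a small ball, so it is contractible. Since $\Sigma_x$ is a round sphere, $v$ is the only direction making angle $\pi$ with $-v$. Therefore $\mathcal T=\lbrace y\in V\text{ s.t. }x\in[x_0,y]\rbrace$, and the shadow
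$$S:=\lbrace y\in V\text{ s.t. }z\in[x_0,y]\rbrace$$
is the subtree of $\mathcal T$ formed by $z$ and its descendants. For $t\in(s,s_1)$ let $A_t$, $Y_t$ and $C_t$ be the sets of points of $S$ of level $\leq t$, $=t$ and $\geq t$ respectively. All these sets are closed in $V$. The set $A_t$ is a star with centre $z$ and $k$ legs, and $Y_t$ consists of its $k$ tips.

The open sets $V\setminus S$ and $V\setminus C_t$ are star-shaped with respect to $x_0$. Indeed, if a point of $[x_0,y]$ belongs to $S$, or to $C_t$, then so does $y$. Hence both sets are contractible. Moreover
$$(V\setminus A_t)\cap(V\setminus C_t)=V\setminus S,\qquad(V\setminus A_t)\cup(V\setminus C_t)=V\setminus Y_t.$$
By the Mayer-Vietoris sequence, the inclusion $V\setminus A_t\subseteq V\setminus Y_t$ is an isomorphism in homology. So restriction gives an isomorphism
\begin{equation}
\label{eq-tips}
H_n(V|A_t)\ \cong\ H_n(V|Y_t)=\bigoplus_{y\in Y_t}H_n(V|y).
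\end{equation}
If $t$ is regular, then $Y_t\subseteq\Reg$ and the right-hand side is $\mathbb{F}^k$. For a class $c\in H_n(V|A_t)$ and a point $y\in A_t\cap\Reg$ we denote by $c(y)\in\mathbb{F}$ the restriction of $c$ to $H_n(V|y)=\mathbb{F}$.
\vspace{1mm}

\noindent\textbf{Comparison of two levels.} Let $t'<t$ be regular. We claim that the restriction map $H_n(V|A_t)\to H_n(V|A_{t'})$ is an isomorphism. By \eqref{eq-tips} it is enough to show that $c(y)=c(y')$ whenever $c\in H_n(V|A_t)$ and the points $y\in Y_t$, $y'\in Y_{t'}$ lie on the same leg.

Let $I=[y',y]$ and let $I_0=[t'v,tv]\subseteq T_x$. The set $\log_x^{-1}(I_0)$ is a finite union of disjoint compact arcs, since there are no branch points at these levels. One of these arcs is $I$. Choose an open set $W\subseteq V$ with $W\cap\log_x^{-1}(I_0)=I$. By restriction and excision, $c$ gives a class in $H_n(W|I)$. Let $e\in H_n(T_x|I_0)=\mathbb{F}$ be its image under $\log_x$. The following diagram commutes:
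$$\begin{array}{ccc}
H_n(W|I)&\longrightarrow&H_n(T_x|I_0)\\
\downarrow&&\downarrow\\
H_n(W|y)&\longrightarrow&H_n(T_x|tv).
\end{array}$$
The right vertical arrow is an isomorphism because $I_0$ is a segment in a Euclidean space. The bottom arrow is an isomorphism too: in a chart around $y$, the map $\log_x$ is continuous and has an invertible differential at $y$, so its local degree is $\pm1$. Thus $c(y)=e$. The same argument at $y'$ gives $c(y')=e$, and the claim follows.
\vspace{1mm}

\noindent\textbf{Conclusion.} As $t$ decreases to $s$, the open sets $V\setminus A_t$ increase to $V\setminus\lbrace z\rbrace$. Singular chains have compact support, so $H_n(V|z)$ is the direct limit of the groups $H_n(V|A_t)$ over the regular levels $t$. These groups have dimension $k$, and the maps between them are isomorphisms. By excision, $b(z)=\dim H_n(V|z)=k$.
\end{proof}

\section{The Liouville Theorem}
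\label{sec-Liouville}

\subsection{The counting measure}
For $T>0$ we define a Borel measure $\nu_T$ on $\G_T$ by
$$\int h\,d\nu_T:=\int_{S\Reg}\ \sum_{\gamma\in\G_T(v)}h(\gamma)\,d\lambda(v).$$
A Borel set $E$ is $\nu_T$-null if and only if $E\cap\G_T(v)=\emptyset$ for almost every $v$.

\begin{prop}
\label{prop-counting}
For every $T>0$ the measure $\nu_T$ is invariant under the flip, and $\lambda$-almost every vector is $T$-good.
\end{prop}
\begin{proof}
Fix a compact set $K$ and let $r=r(K)$.
\vspace{1mm}

\noindent\textbf{Short geodesics.} Let $h\geq0$ be a bounded Borel function on $X\times X$ that vanishes outside $\lbrace(x,y)\in K\times K\text{ s.t. }d(x,y)<r\rbrace$. Integrating \eqref{eq-area} in $x$ we obtain
$$\iint h(x,y)\,J(x,y)\,d\mu(x)\,d\mu(y)=\int_0^r\tau^{n-1}\int h(\sigma(0),\sigma(\tau))\,d\nu_\tau(\sigma)\,d\tau.$$
The left-hand side is finite. By Proposition \ref{prop-symmetry} it does not change if we exchange the two arguments of $h$. We apply this to the functions $h(x,y)=f(x,y)\,\chi(d(x,y))$, where $f$ runs over a countable dense set of non-negative continuous functions on $K\times K$ and $\chi$ is the characteristic function of a subinterval of $(0,r)$.

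A geodesic of length $\tau<r$ with endpoints in $K$ is determined by its endpoints. So for almost every $\tau\in(0,r)$, the restriction of $\nu_\tau$ to the geodesics with endpoints in $K$ is finite and flip-invariant. We call such values of $\tau$ \emph{admissible}. Since $\lambda$ is invariant under $v\mapsto-v$, for admissible $\tau$ we have
\begin{equation}
\label{eq-transport}
\int_{S\Reg}\ \sum_{\sigma'(0)=v}H(\sigma)\,d\lambda(v)=\int_{S\Reg}\ \sum_{\sigma'(\tau)=v}H(\sigma)\,d\lambda(v).
\end{equation}
Here $H\colon\G_\tau\to[0,+\infty]$ is any universally measurable function that vanishes on the geodesics not contained in $K$.
\vspace{1mm}

\noindent\textbf{Long geodesics.} The admissible values have full measure in $(0,r)$. So there is a subdivision $0=t_0<t_1<\dots<t_N=T$ such that all the differences $t_{i+1}-t_i$ are admissible. Let $h\geq0$ be a Borel function on $\G_T$ that vanishes on the geodesics not contained in $K$, and set
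$$\mathcal I_i(h):=\int_{S\Reg}\ \sum_{\gamma'(t_i)=v}h(\gamma)\,d\lambda(v).$$
For $\sigma\in\G_{t_{i+1}-t_i}$ let $H(\sigma)$ be the sum of $h(\gamma)$ over all $\gamma\in\G_T$ whose restriction to $[t_i,t_{i+1}]$ is $\sigma$. For this function the two sides of \eqref{eq-transport} are $\mathcal I_i(h)$ and $\mathcal I_{i+1}(h)$. Hence
\begin{equation}
\label{eq-all-equal}
\mathcal I_0(h)=\mathcal I_1(h)=\dots=\mathcal I_N(h).
\end{equation}
Now $\mathcal I_0(h)$ is the integral of $h$ with respect to $\nu_T$, and $\mathcal I_N(h)$ is its integral with respect to the flip of $\nu_T$. As $K$ is arbitrary, $\nu_T$ is flip-invariant.
\vspace{1mm}

\noindent\textbf{Good vectors.} By Lemma \ref{lemma-generic} and Proposition \ref{prop-branching} there is a $\lambda$-null Borel set $Z$ that contains all the vectors based in $K$ which are not $r$-good. Let $E_i$ be the set of $\gamma\in\G_T$ contained in $K$ such that $\gamma(t_i)\notin\Reg$ or $\gamma'(t_i)\in Z$. The functional $\mathcal I_i$ vanishes on the characteristic function of $E_i$. So $\nu_T(E_i)=0$ by \eqref{eq-all-equal}.

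Consider the vectors $v$ based at points $x$ with $\overline B(x,T)\subseteq K$. For almost every such $v$ we have shown that, for all $\gamma\in\G_T(v)$ and all $i$, the point $\gamma(t_i)$ is in $\Reg$ and the vector $\gamma'(t_i)$ is $r$-good. Since $\gamma(t_i)\in\Reg$, the extensions of $\gamma|_{[0,t_i]}$ are exactly the geodesics with initial vector $\gamma'(t_i)$. Induction on $i$ shows that $v$ is $t_i$-good, so $v$ is $T$-good. Again $K$ is arbitrary, and the proof is complete.
\end{proof}

Applying Proposition \ref{prop-counting} to all integers $T$, we see that almost every vector is good. This proves Theorem \ref{theo-intro-branching}.

\subsection{Proof of Theorem \ref{theo-intro-Liouville}}
\label{subsec-proof}
Let $v$ be good and $\gamma\in\G_T(v)$. Then $1\leq b(\gamma(t))<+\infty$ for all $t$, and $b(\gamma(t))=1$ for all but finitely many $t$. We define the \emph{weight} of $\gamma$ as
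$$w(\gamma):=\prod_{0<t<T}\frac{1}{b(\gamma(t))}.$$
By Definition \ref{def-good}, this is the probability that the random path of Theorem \ref{theo-intro-Liouville}.(iii) begins with $\gamma$. There is no branching at time $0$, because $b(\gamma(0))=1$. In particular, for $0<S<T$ and $\sigma\in\G_S(v)$,
\begin{equation}
\label{eq-weights}
\sum_{\gamma\in\G_T(v)}w(\gamma)=1,\qquad\sum_{\gamma\in\G_T,\ \gamma|_{[0,S]}=\sigma}w(\gamma)=w(\sigma).
\end{equation}

The function $w$ is defined $\nu_T$-almost everywhere, and it is measurable. Indeed, for large $N$ we have $w(\gamma)=\prod_{j=0}^{N-1}n_j^{-1}$, where $n_j$ is the number of elements of $\G_{(j+1)T/N}(v)$ that agree with $\gamma$ on $[0,jT/N]$. We set
$$\m_T:=w\cdot\nu_T.$$

The weight of $\gamma$ depends only on the points through which $\gamma$ passes, and not on its orientation. So $\m_T$ is flip-invariant by Proposition \ref{prop-counting}. By \eqref{eq-weights}, the map $\gamma\mapsto\gamma'(0)$ sends $\m_T$ to $\lambda$, so $\m_T$ is a Radon measure. Again by \eqref{eq-weights}, restriction to $[0,S]$ sends $\m_T$ to $\m_S$. Conjugating with the flips, we find that restriction to $[T-S,T]$ also sends $\m_T$ to $\m_S$. Combining the two statements:
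\begin{equation}
\label{eq-consistent}
\text{restriction to any }[a,a+S]\subseteq[0,T]\text{ sends }\m_T\text{ to }\m_S.
\end{equation}

We regard $\m_{2T}$ as a measure on the geodesics defined on $[-T,T]$. By \eqref{eq-consistent} these measures are compatible with each other. On the geodesics with $\gamma(0)$ in a given compact set they form an inverse system of finite measures on compact spaces. Kolmogorov's theorem gives a Radon measure $\m$ on $\G X$ whose restriction to every interval of length $S$ is $\m_S$.

This description of $\m$ is invariant under translations and under reversal of time, which gives (i) and the invariance under the flip. Items (ii) and (iii) hold by construction. They determine the law of $\gamma|_{[0,+\infty)}$, and by (i) this law determines $\m$. So $\m$ is unique, and therefore it is invariant under isometries. \qed

\begin{proof}[Proof of Corollary \ref{cor-intro-manifolds}]
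In a homology manifold $b\equiv1$, so a good vector is the initial vector of exactly one ray. For almost every $v$ both $v$ and $-v$ are good, and then $\gamma_v$ is unique. Hence $\gamma\mapsto\gamma'(0)$ is an isomorphism between the measure spaces $(\G X,\m)$ and $(S\Reg,\lambda)$. It conjugates $\Phi_t$ to the map $v\mapsto\gamma_v'(t)$.
\end{proof}

\section{Unimodular actions on CAT$(0)$-spaces}
\label{sec-actions}

In this section $X$ is a proper, geodesically complete CAT$(0)$-space of dimension $n$, and $G<\textup{Isom}(X)$ is closed and unimodular, with Haar measure $dg$. All geodesics are now minimizing, and the maps $\log_x$ are globally defined and $1$-Lipschitz. Thus $J\leq1$, and \eqref{eq-area} holds on balls of any radius.

\subsection{Recurrence}
\label{subsec-recurrence}
Since the action is proper, there is a continuous function $c\colon X\to[0,+\infty)$ such that $\int_Gc(g^{-1}x)\,dg=1$ for all $x$. It can be chosen with compact support if $G$ is cocompact. The \emph{covolume} of $G$ is $\int_Xc\,d\mu$. It does not depend on $c$, by the computation \eqref{eq-cutoff} below.

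Assume that the covolume is finite. For a $G$-invariant Borel function $f\geq0$ on $\G X$ we set
$$\int f\,d\overline\m:=\int f(\gamma)\,c(\gamma(0))\,d\m(\gamma).$$
This defines a finite measure $\overline\m$ on the $\sigma$-algebra of $G$-invariant Borel sets.

\begin{lemma}
\label{lemma-quotient}
The measure $\overline\m$ is invariant under the geodesic flow. A $G$-invariant Borel set is $\overline\m$-null if and only if it is $\m$-null.
\end{lemma}
\begin{proof}
Let $c_1,c_2\geq0$ be continuous functions on $\G X$ such that $\int_Gc_i(g^{-1}\gamma)\,dg=1$ for all $\gamma$. By unimodularity we also have $\int_Gc_1(g\gamma)\,dg=1$. Since $\m$ and $f$ are $G$-invariant,
\begin{equation}
\label{eq-cutoff}
\begin{aligned}
\int fc_1\,d\m&=\iint f(\gamma)\,c_1(\gamma)\,c_2(g^{-1}\gamma)\,dg\,d\m\\
&=\iint f(\gamma)\,c_1(g\gamma)\,c_2(\gamma)\,dg\,d\m=\int fc_2\,d\m.
\end{aligned}
\end{equation}
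We take $c_1(\gamma)=c(\gamma(0))$ and $c_2=c_1\circ\Phi_t$. The flow invariance of $\m$ then gives that of $\overline\m$. Finally, for a $G$-invariant set $E$ we have $\m(E)=\int_G\int_Ec_1(g^{-1}\gamma)\,d\m\,dg=\int_G\overline\m(E)\,dg$.
\end{proof}

A geodesic $\gamma$ is \emph{recurrent modulo $G$} if there are $t_k\to+\infty$ and $g_k\in G$ such that $g_k^{-1}\Phi_{t_k}\gamma\to\gamma$.

\begin{proof}[Proof of Theorem \ref{theo-intro-recurrence}]
(i) We apply Poincar\'e's recurrence theorem to $\overline\m$ and to the sets $G\cdot O$, where $O$ runs over a countable basis of $\G X$. By Lemma \ref{lemma-quotient}, $\m$-almost every $\gamma$ is recurrent modulo $G$.

For such a $\gamma$ set $\sigma_k=g_k^{-1}\Phi_{t_k}\gamma$. Then $d(g_k\gamma(0),\gamma(t_k))\to0$, so $g_k\gamma(0)\to\gamma(+\infty)$. Moreover $g_k^{-1}\gamma(0)=\sigma_k(-t_k)\to\gamma(-\infty)$, because $\sigma_k\to\gamma$. So the endpoints of $\gamma$ are $G$-dual. The $G$-dual pairs form a closed subset of $\partial X\times\partial X$, and the recurrent geodesics are dense in $\supp\m$. This proves (i).

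(ii) By Theorem \ref{theo-intro-Liouville}.(ii), almost every vector is the initial vector of a geodesic in $\supp\m$. Every neighbourhood of $x$ has positive $\mu$-measure, by Proposition \ref{prop-LN}. So we can find $\gamma_k\in\supp\m$ such that $x_k:=\gamma_k(0)\in\Reg$ converges to $x$ and $\angle_{x_k}(p,\gamma_k(1))\to\pi$. Let $\gamma\in\supp\m$ be a limit of a subsequence. Angles are upper semicontinuous (\cite[Proposition II.3.3]{BH99}), so $\angle_x(p,\gamma(1))=\pi$. If $x\in\Reg$, this forces $\gamma'(0)$ to be opposite to the direction of $p$, which is arbitrary.

(iii) Let $f$ be such a function, and let $\gamma$ be recurrent modulo $G$. Then $f(\gamma(t_k))\to f(\gamma(0))$. A convex function on $[0,+\infty)$ with this property is constant. By continuity, $f$ is constant on $\gamma|_{[0,+\infty)}$ for every $\gamma\in\supp\m$. Now let $x\in\overline\Reg$ and $p\neq x$. By (ii), the segment $[p,x]$ extends to a ray along which $f$ is convex and eventually constant, hence non-increasing. Therefore $f(x)\leq f(p)$.
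\end{proof}

\subsection{The duality condition}
We use three classical facts from \cite[Theorems VI 7, IV 3 and VII 2]{HW41}.
\begin{itemize}
\item[-] A continuous map from a compact metric space to a metric space, with totally disconnected fibres, does not lower the topological dimension.
\item[-] An $n$-dimensional subset of $\R^n$ has non-empty interior.
\item[-] A separable metric space of topological dimension at least $n$ has positive $n$-dimensional Hausdorff measure.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor-intro-duality}]
We first show that every non-empty open set $U$ has positive $\mu$-measure. By Proposition \ref{prop-LN} there is a subset $Q\subseteq X$ homeomorphic to an $n$-cube. Fix $x\in U$, and send $y\in Q$ to the point of $[x,y]$ at distance $\varepsilon\,d(x,y)$ from $x$. For small $\varepsilon>0$ this maps $Q$ into $U$. Each fibre is contained in $\lbrace x\rbrace$ or in a set $E(x,z,\rho)$, so it is totally disconnected. Hence $U$ has dimension at least $n$, and $\mu(U)>0$.

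Now let $U$ and $V$ be non-empty open sets. By the previous step $V$ meets $\Reg$, so it contains an $n$-cube $Q'$. Let $x\in U\cap\Reg$. The fibre of $\log_x$ over a non-zero vector $\rho v$ is $E(x_0,x,\rho)$, where $x_0$ is any point in the direction $-v$. So $\log_x(Q')$ has dimension $n$, and it has non-empty interior in $T_x$. Integrating over $x\in U\cap\Reg$ we get
$$\int_0^{+\infty}T^{n-1}\,\nu_T\big(\lbrace\sigma\text{ s.t. }\sigma(0)\in U,\ \sigma(T)\in V\rbrace\big)\,dT>0.$$
Since $w>0$ almost everywhere, some geodesic in $\supp\m$ passes through $U$ and then through $V$.

Given $\gamma\in\G X$ and $L>0$, we take for $U$ and $V$ arbitrarily small balls around $\gamma(-L)$ and $\gamma(L)$. The distance between geodesics is convex and $\supp\m$ is flow-invariant. So $\gamma$ is approximated on $[-L,L]$ by elements of $\supp\m$. Thus $\supp\m=\G X$, and Theorem \ref{theo-intro-recurrence}.(i) gives the duality condition.
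\end{proof}

\subsection{Branching and entropy}
\label{subsec-entropy}
Suppose that $G$ is cocompact, and normalize $\overline\m$ to be a probability measure. The \emph{branching rate} of the action is
$$\beta:=\int\ \sum_{0<t\leq1}\log b(\gamma(t))\ d\overline\m(\gamma).$$
For graphs, the next estimate is essentially the Moore bound of Alon, Hoory and Linial \cite{AHL02}. Equality holds for regular trees.

\begin{prop}
\label{prop-entropy}
For every $o\in X$ we have
$$\beta\leq\liminf_{\rho\to+\infty}\frac1\rho\log\mu(B(o,\rho)).$$
In particular $\beta\leq\frac{1}{r_0}\log(1+P_0)$ if $X$ is $(P_0,r_0)$-packed in the sense of \cite{Cav23}.
\end{prop}
\begin{proof}
By Lemma \ref{lemma-quotient}, the $\overline\m$-mean of $-\log w(\gamma|_{[0,T]})$ is additive in $T$. It is also monotone, so it equals $\beta T$. By Jensen's inequality, the mean of $1/w(\gamma|_{[0,T]})$ is at least $e^{\beta T}$. We now use \eqref{eq-area} with $h=1$, the bound $J\leq1$, and the identity $\nu_T=w^{-1}\m_T$. They give
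$$\frac{\int c(x)\,\mu(B(x,\rho))\,d\mu(x)}{\int c\,d\mu}\ \geq\ \textup{vol}(\mathbb{S}^{n-1})\int_0^\rho T^{n-1}e^{\beta T}\,dT.$$
The first statement follows, since $c$ has compact support. If $X$ is $(P_0,r_0)$-packed, then $B(o,\rho)$ is covered by at most $P_0(1+P_0)^{\rho/r_0}$ closed balls of radius $2r_0$ (\cite[Theorem 4.2]{CavS20}). These balls have uniformly bounded measure by cocompactness.
\end{proof}

\subsection{Examples}
We end with three examples that mark the limits of our results.

\begin{ex}
Theorem \ref{theo-intro-Liouville} does not extend to the strata of lower dimension. Join two flat $2$-tori by a segment, and consider a flow-invariant measure on geodesics that projects to the Liouville measure on the tori. Almost no vector of a torus points towards an endpoint of the segment. So the geodesics that visit both a torus and the segment form a null set. Every geodesic that meets the segment also visits a torus, hence the segment receives no mass.
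\end{ex}

\begin{ex}
\label{ex-cone}
The support of $\m$ can be a proper subset of $\G X$, even for manifolds. Let $X$ be the universal cover of a closed flat surface with a cone point of angle larger than $2\pi$. Consider the geodesics that pass through a cone point making an angle larger than $\pi$ on both sides. They form a non-empty open subset of $\G X$. This set is $\m$-null, because a geodesic with good initial vector has only finitely many extensions of any given length.
\end{ex}

\begin{ex}
Unimodularity cannot be dropped from Theorem \ref{theo-intro-recurrence}. Let $X$ be a regular tree of valency at least $3$, and let $G$ be the stabilizer of an end $\omega$. This group is closed, totally disconnected and cocompact. Suppose that $g_kx\to\xi$ and $g_k^{-1}x\to\eta$. Then $g_k\zeta\to\xi$ for every end $\zeta\neq\eta$, so one of $\xi$ and $\eta$ equals $\omega$. But $\m$-almost no geodesic has $\omega$ as an endpoint.
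\end{ex}

\end{document}
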